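\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[height=22cm,width=15cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ldiv}{L^2_{\mathrm{div}}}
\newcommand{\uapp}{u_{\mathrm{app}}}
\newcommand{\uo}{u^{\mathrm{o}}}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\curl}{curl}
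\DeclareMathOperator{\supp}{supp}

\title{Controllability of the Navier-Stokes equation with no-slip walls by a force which does not depend on the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the incompressible Navier-Stokes equation in a 2D or 3D domain with an analytic no-slip wall, controlled by a force supported in an arbitrary open subset. We prove that any two smooth compactly supported velocity fields can be joined, in arbitrarily small time, by one smooth force which does not depend on the viscosity $\nu$: every Leray solution reaches the target up to $O(\nu^{1/4})$ in the energy norm and dissipates an energy $O(\nu^{1/2})$. In particular, starting from rest, the cost of approximate controllability stays bounded when the Reynolds number tends to infinity.

Lions' controllability problem was recently solved for each fixed viscosity in \cite{HLZ,LLWZ}, which removed the phantom force of \cite{CMSZ}. Our result concerns the high Reynolds number regime, where the control has to prevent the boundary layer from separating.

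The proof has two parts. We control the Euler equation exactly, with flows which are large inside the domain but almost at rest near the wall. We then justify the inviscid limit along all such flows, by means of an approximate solution whose error is exponentially small in $\nu^{-1/2}$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and statement of the main result}

\subsection{Historical context}

Jacques-Louis Lions asked in \cite{Lions91} whether a viscous fluid can be driven from one state to another by acting only on a small part of the container. His interest in the question was tied to turbulence \cite{Lions90}, hence to small viscosities. The main obstacle is the boundary layer created by the no-slip condition. Coron, Marbach and Sueur \cite{CMS} treated the Navier slip-with-friction condition, whose layer is weaker. With Zhang \cite{CMSZ}, they treated the no-slip condition in a rectangle, at the price of a small ``phantom'' force acting in the whole domain. Very recently, Huang, Liu and Zhuo \cite{HLZ} and Liao, L\"u, Wang and Zhang \cite{LLWZ} solved Lions' problem in all smooth bounded domains (see also \cite{HLZZ}).

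In these last works the viscosity is fixed first. The controls are oscillations of large amplitude and high frequency, which are chosen afterwards. This leaves open the question of the cost: can a fluid with no-slip walls be controlled with bounded means when the Reynolds number tends to infinity? A control which is bounded uniformly in $\nu$ faces the inviscid limit with the no-slip condition, over a time long enough to carry particles across the domain. For general flows the validity of this limit is a well-known open problem \cite{Kato}.

\subsection{Statement of the main result}

Let $d \in \{2,3\}$ and $\T := (\R/\ell\mathbb{Z})^d$. Let $\Omega$ be a connected open subset of $\T$, lying on one side of its boundary $\Gamma$, which is a nonempty real analytic hypersurface. This covers the bounded analytic domains of $\R^d$, as well as periodic channels and ducts. We consider
\begin{equation} \label{ns}
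 \left\{
 \begin{aligned}
  \p_t u + (u\cdot\nabla) u - \nu \Delta u + \nabla p & = f && \text{in } (0,T)\times\Omega, \\
  \diverg u & = 0 && \text{in } (0,T)\times\Omega, \\
  u & = 0 && \text{on } (0,T)\times\Gamma.
 \end{aligned}
 \right.
\end{equation}
Let $\cV$ be the space of divergence free fields in $C^\infty_c(\Omega)$, $\ldiv$ its closure in $L^2(\Omega)$ and $\PP$ the orthogonal projection on $\ldiv$. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$. A \emph{Leray solution} is a weak solution $u \in C_w([0,T];\ldiv) \cap L^2((0,T);H^1_0)$ which satisfies the energy inequality starting from time $0$ and from almost every time. An \emph{Euler solution} with force $f$ is a smooth divergence free field $y$, tangent to $\Gamma$, such that $\p_t y + \PP (y\cdot\nabla) y = \PP f$.

\begin{theorem} \label{thm.main}
 Let $\omega \subset \Omega$ be a nonempty open set and $u_0,u_1 \in \cV$. There exists $T_0 > 0$ such that, for every $T \in (0,T_0]$, there exist a force $f \in C^\infty_c((0,T)\times\omega)$, an Euler solution $y$ with force $f$ satisfying $y(0) = u_0$ and $y(T) = u_1$, and $C > 0$, with the following property. For every $\nu \in (0,1]$, every Leray solution to \eqref{ns} with $u(0) = u_0$ satisfies
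 \begin{equation} \label{conv}
  \sup_{t \in [0,T]} \| u(t) - y(t) \| \leq C \nu^{1/4}
  \quad \text{and} \quad
  \nu \int_0^T \|\nabla u\|^2 \dd t \leq C \nu^{1/2}.
 \end{equation}
 In particular $\|u(T) - u_1\| \leq C \nu^{1/4}$. If $u_0 = 0$ or $u_1 = 0$, this holds for every $T > 0$.
\end{theorem}

The force depends neither on the viscosity nor on a prescribed accuracy. Combining this with \cite{HLZ} for moderate viscosities, we bound the cost over the whole range of Reynolds numbers.

\begin{corollary} \label{cor.cost}
 Assume that $\Omega$ is a bounded analytic domain of $\R^d$, and let $T,\eta > 0$. Let either $u_0 = 0$ and $u_1 \in \ldiv$, or $u_0 \in \cV$ and $u_1 = 0$. There is a finite set of forces in $C^\infty_c((0,T)\times\omega)$ such that, for every $\nu \in (0,1]$, one of them yields $\|u(T) - u_1\| \leq \eta$ for every Leray solution starting from $u_0$.
\end{corollary}

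Theorem \ref{thm.main} rests on the following inviscid limit result. Let $z$ be the distance to $\Gamma$, let $n := \nabla z$ and $\Omega_r := \{ x \in \Omega;\ z(x) < r \}$. We call $\delta > 0$ \emph{admissible} when $(x,z) \mapsto x + z n(x)$ is an analytic diffeomorphism from $\Gamma\times[0,8\delta]$ onto $\overline{\Omega_{8\delta}}$. Every small $\delta$ is admissible.

\begin{theorem} \label{thm.limit}
 Let $\delta$ be admissible. There exists $\theta > 0$, depending only on $\Omega$ and $\delta$, with the following property. Let $y$ be an Euler solution on $[0,1]$ with a smooth force $f$, such that
 \begin{equation} \label{quiet}
  y(0) = 0, \quad f = 0 \quad \text{and} \quad |y| + |\p_t y| \leq \theta \quad \text{in } \Omega_{6\delta}.
 \end{equation}
 Then there exists $C$ such that \eqref{conv} holds, with $T = 1$, for every $\nu \in (0,1]$ and every Leray solution to \eqref{ns} with $u(0) = y(0)$.
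\end{theorem}

The point of Theorem \ref{thm.limit} is that $\theta$ does not depend on the size of $y$ outside $\Omega_{6\delta}$.

\subsection{Comments and references}

\begin{remark}[Role of the nonlinearity]
 Nothing similar holds for the Stokes equation. Indeed, if its forces are supported in $\omega$ and bounded in $L^1(L^2)$, and if $\phi \in \cV$ vanishes in $\omega$, then $\int (u(T) - u_0)\cdot\phi = \nu \iint u \cdot \Delta\phi$ tends to $0$. The bounded cost is thus due to convection. Moreover, the control is asymptotically lossless: by \eqref{conv}, its work $\iint f \cdot u$ equals $\frac12\|u_1\|^2 - \frac12\|u_0\|^2 + O(\nu^{1/4})$.
\end{remark}

\begin{remark}[Boundary controls]
 Let $D$ be the rectangle of \cite{CMSZ}, or one of the two 3D domains suggested there (a box with two opposite walls, a circular duct). We can embed $D$ in a periodic channel or duct $\Omega$ and choose $\omega$ outside $\overline D$. For data compactly supported in $D$, Theorem \ref{thm.main} then gives trajectories in $D$ without any distributed force. Their traces on the open ends are boundary controls. These are bounded in $L^2$ uniformly in $\nu$, by \eqref{conv} and the inequality $\|v\|_{L^2(\p D)}^2 \leq C \|v\| \|v\|_{H^1}$.
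\end{remark}

\begin{remark}[Comparison with earlier results on the inviscid limit]
 The limit was justified for analytic data in a half-space by Sammartino and Caflisch \cite{SC}. It was extended to data whose vorticity is supported away from a flat wall \cite{Mae,FTZ}, to data which are analytic near a flat wall \cite{KVW,Wang}, and to planar analytic domains \cite{BNNT}. In these results, the time of validity depends on a norm of the flow in the whole domain. They do not apply to the flows needed for control, which are very large in the interior.
\end{remark}

\begin{remark}[Origin of the tools]
 The transport of the vorticity into $\omega$ by a potential flow is Coron's return method \cite{Coron,Glass}. Runge approximation was used to move sets of particles by Glass and Horsin \cite{GH}. The ideas of transporting only a compact subset and of cancelling a one-form piece by piece appear in \cite{HLZ,LLWZ}, and \cite{HLZ} also makes a wall trace small by duality. Tangential analyticity is the tool of \cite{CMSZ}, and Gaussian weights were used with it in \cite{ZZ}. Stopping a divergent iteration after $O(1/\e)$ steps is classical in averaging theory \cite{Nei}.
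\end{remark}

\begin{remark}[What is not proved]
 Theorem \ref{thm.main} assumes that the wall is analytic and that the initial data vanishes near it. Such data are dense in $\ldiv$, but our stability estimate is not uniform in $\nu$, so density does not extend the result to all initial data. These assumptions serve to beat boundary layer instabilities, whose growth rate can be of order $\nu^{-1/2}$ \cite{Gre}. We do not treat merely smooth walls, and we do not bound the cost of \emph{exact} controllability at positive viscosity.
\end{remark}

\subsection{Strategy of the proof and plan of the paper}

The proof is divided into two independent steps. The first one is inviscid.

\begin{proposition}[Exact control with an almost resting wall] \label{prop.A}
 Let $\omega$ be an open ball, $u_* \in \cV$ and $\delta$ be admissible, with $\overline\omega \cup \supp u_* \subset \Omega\setminus\overline{\Omega_{8\delta}}$. For every $\theta > 0$, there exists $\tau_0 > 0$ such that, for every $\tau \in (0,\tau_0]$, there is an Euler solution $y$ on $[0,1]$, with force in $C^\infty_c((0,1)\times\omega)$, such that $y(0) = \tau u_*$, $y = 0$ near $t = 1$, and $|y| + |\p_t y| \leq \theta$ in $\Omega_{6\delta}$.
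\end{proposition}

In the second step we set $\e := \sqrt{\nu}$. The boundary layer has a gradient of order $\theta/\e$, so the energy estimate loses a factor $e^{C\theta/\e}$. We construct an approximate solution which is accurate enough to afford this loss.

\begin{proposition}[Exponentially accurate approximate solution] \label{prop.B}
 Let $\delta$ be admissible. There exist $\theta, c > 0$ such that, for every Euler solution satisfying \eqref{quiet}, there exists $C_y$ such that the following holds for small $\e$. There is a bounded divergence free field $\uapp \in H^1((0,1);L^2) \cap L^2((0,1);H^2 \cap H^1_0)$, with $\uapp(0) = y(0)$, such that $\mathcal{E} := \PP(\p_t \uapp + (\uapp\cdot\nabla)\uapp - \e^2\Delta\uapp - f)$ and $\uapp$ satisfy
 \begin{gather}
  \| \mathcal{E} \|_{L^1(L^2)} \leq C_y e^{-2c/\e},
  \qquad
  \| \nabla \uapp \|_{L^1(L^\infty)} \leq C_y + c/\e, \label{B1} \\
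  \| \uapp - y \|_{L^\infty(L^2)} + \e \| \nabla \uapp \|_{L^2(L^2)} \leq C_y \e^{1/2}. \label{B2}
 \end{gather}
\end{proposition}

\paragraph{Proof of Theorem \ref{thm.limit}.}
Let $u$ be a Leray solution. We use $\uapp$ as a test function and combine the result with the energy inequality, as in the proof of weak-strong uniqueness. For $D := u - \uapp$, this gives
\begin{equation} \label{relative}
 \frac12 \|D(t)\|^2 + \nu \int_0^t \|\nabla D\|^2 \leq - \int_0^t \int_\Omega \big( (D\cdot\nabla)\uapp + \mathcal{E} \big) \cdot D.
\end{equation}
By Gr\"onwall's lemma and \eqref{B1}, $\sup \|D\| \leq C e^{-c/\e}$. Going back to \eqref{relative}, we get $\nu \int_0^1 \|\nabla D\|^2 \leq C e^{-c/\e}$. With \eqref{B2}, this proves \eqref{conv} for small $\nu$. For the other values of $\nu \leq 1$, \eqref{conv} follows from the energy inequality with a larger constant. \qed

\paragraph{Proof of Theorem \ref{thm.main}.}
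We choose the parameters in the following order.
\begin{itemize}
 \item We replace $\omega$ by a small ball. We take $\delta$ admissible and such that $\overline\omega$, $\supp u_0$ and $\supp u_1$ do not meet $\overline{\Omega_{8\delta}}$. Let $\theta$ be given by Theorem \ref{thm.limit}.
 \item We apply Proposition \ref{prop.A} to $u_0$ and to $-u_1$, with $\theta/4$. Let $T_0 \leq 1$ be smaller than both values of $\tau_0$. For $T \leq T_0$, let $y_0$ and $y_1$ be the two solutions associated with $\tau = T/2$. We take the null solution when the data vanishes.
 \item We set $\tilde y(t) := 2y_0(2t)$ for $t \leq 1/2$ and $\tilde y(t) := -2y_1(2-2t)$ for $t \geq 1/2$. This is an Euler solution, with a force $\tilde f \in C^\infty_c((0,1)\times\omega)$. It joins $Tu_0$ to $Tu_1$ and satisfies \eqref{quiet}.
 \item We set $y(t) := T^{-1}\tilde y(t/T)$ and $f(t) := T^{-2}\tilde f(t/T)$. If $u$ is a Leray solution to \eqref{ns}, then $Tu(Tt)$ is a Leray solution with viscosity $\nu T$ and force $\tilde f$. Hence Theorem \ref{thm.limit} yields \eqref{conv}.
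 \item Let $T > T_0$. If $u_0 = 0$, we wait until time $T - T_0$, and $u$ vanishes until then. If $u_1 = 0$, we extend $y$ and $f$ by zero after $T_0$. Both vanish on $[T_0/2,T]$, so the energy inequality, started at a suitable time in $(T_0/2,T_0)$, extends \eqref{conv} to $[0,T]$. \qed
\end{itemize}

\paragraph{Proof of Corollary \ref{cor.cost}.}
Since $\cV$ is dense in $\ldiv$, Theorem \ref{thm.main} gives one force which works for all $\nu$ below some $\nu_0 > 0$. Let $\nu_* \in [\nu_0,1]$. By \cite[Corollary 6]{HLZ}, for the viscosity $\nu_*$, there exist $f \in C^\infty_c((0,T)\times\omega)$ and a strong solution $\bar u \in H^1(L^2)\cap L^2(H^2)$ with $\bar u(0) = u_0$ and $\|\bar u(T) - u_1\| \leq \eta/2$. Inequality \eqref{relative} holds with $\bar u$ in place of $\uapp$ and $\mathcal{E} = (\nu_*-\nu)\PP\Delta\bar u$. Its quadratic term is at most $\nu\|\nabla D\|^2 + C\nu^{-3}\|\nabla\bar u\|^4\|D\|^2$. So the same force works for $\nu$ close to $\nu_*$, and we conclude by compactness of $[\nu_0,1]$. \qed

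\medskip

Proposition \ref{prop.A} is proved in Section \ref{sec.euler}. Section \ref{sec.tools} contains the linear estimates near the wall. Proposition \ref{prop.B}, which is the core of the paper, is proved in Section \ref{sec.app}.

\section{Euler flows which are almost at rest near the wall} \label{sec.euler}

\subsection{Transport of one-forms}

When $d = 2$, the symbols $\curl$ and $\times$ are understood by viewing planar fields as 3D fields. Let $y$ be smooth, divergence free and tangent to $\Gamma$. We set
\begin{equation} \label{lie}
 L_y m := (y\cdot\nabla) m + \sum_k m_k \nabla y_k = \curl m \times y + \nabla (y\cdot m).
\end{equation}
The linear equation $\p_t m + L_y m = f$ is solved along the flow of $y$, which transports supports. Since $L_y \nabla q$ is a gradient, $v := \PP m$ then satisfies
\begin{equation} \label{linear}
 \p_t v + \PP L_y v = \PP f.
\end{equation}
By an $L^2$ estimate, \eqref{linear} has at most one smooth solution in $\ldiv$ for given initial data. Finally, $y$ is an Euler solution with force $f$ if and only if $v = y$ solves \eqref{linear}.

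\subsection{Construction of the base flow}

We work under the assumptions of Proposition \ref{prop.A}. We fix a ball $\omega_1 \Subset \omega$ and we set $\Omega' := \Omega\setminus\overline{\Omega_{7\delta}}$, which is connected.

\begin{lemma} \label{lem.runge}
 Let $B = B(x_0,2r)$ be a ball whose closure lies in $\Omega'\setminus\overline{\omega_1}$. Let $\mathbf{e} \in \R^d$ and $\theta' > 0$. There exists $m \in C^\infty_c(\omega_1)$ such that $|\PP m - \mathbf{e}| \leq \theta'$ in $B(x_0,r)$ and $|\PP m| \leq \theta'$ in $\Omega_{6\delta}$.
\end{lemma}

\begin{proof}
 Outside $\omega_1$, $\PP m$ is the gradient of a harmonic function with null Neumann data on $\Gamma$. By local elliptic estimates, it is enough to approximate $\mathbf{1}_B \mathbf{e}$ in $L^2(\Omega_{7\delta}\cup B)$.

 Let $F \in L^2(\Omega_{7\delta}\cup B)$, extended by zero, be orthogonal to all the fields $\PP m$. Then $\PP F = F - \nabla q$ vanishes in $\omega_1$. In the connected open set $\Omega'\setminus\overline B$, the field $\PP F = -\nabla q$ is harmonic, so it vanishes there. Hence $q$ is constant on $\p B$, and $\int_B \nabla q = 0$. Also $\mathbf{1}_B \PP F$ is divergence free with compact support, so $\int_B \PP F = 0$. Thus $\int_B F\cdot\mathbf{e} = 0$, and the Hahn-Banach theorem concludes.
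\end{proof}

\begin{lemma} \label{lem.base}
 There are open balls $B_1,\dots,B_p$ covering $\supp u_*$ with the following property. For every $\theta > 0$, there exist $m^0 \in C^\infty_c((0,1)\times\omega)$ and compact intervals $I_i \subset (0,1)$ of positive length such that $y^0 := \PP m^0$ satisfies $|y^0| + |\p_t y^0| \leq \theta/2$ in $\Omega_{6\delta}$, and its flow maps $\overline{B_i}$ into $\omega$ at all times $t \in I_i$.
\end{lemma}

\begin{proof}
 Let $x \in \supp u_*$. If $x \in \omega$, we take a ball $B_x \Subset \omega$ containing $x$, and $m_x := 0$. Otherwise, let $\gamma : [0,1] \to \Omega'\setminus\overline{\omega_1}$ be a smooth path from $x$ to a point of $\omega$, constant near both ends. Let $r > 0$ be such that $B(\gamma(s),8r) \Subset \Omega'\setminus\overline{\omega_1}$ for all $s$, and $B(\gamma(1),2r) \subset \omega$. We set $B_x := B(x,r)$.

 Let $(\alpha_l)$ be a finite partition of unity on $[0,1]$, with points $s_l$ such that $|\gamma - \gamma(s_l)| \leq r$ on $\supp \alpha_l$. Lemma \ref{lem.runge}, applied to $B(\gamma(s_l),8r)$ and to the $k$-th basis vector, gives fields $m_{l,k}$. We set $m_x(s) := \sum_{l,k} \alpha_l(s) \dot\gamma_k(s) m_{l,k}$. With a constant $C_x$ independent of $\theta'$, we have
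 \[
  |\PP m_x(s) - \dot\gamma(s)| \leq C_x \theta' \ \text{ in } B(\gamma(s),2r),
  \qquad
  |\PP m_x| + |\p_s \PP m_x| \leq C_x \theta' \ \text{ in } \Omega_{6\delta}.
 \]
 If $C_x\theta' < r$, the flow of $\PP m_x$ carries $\overline{B_x}$ into $\omega$. We then pause for a unit time, and we apply $-\PP m_x(1-s)$, which brings every particle back to its initial position.

 The balls $B_x$ do not depend on $\theta'$. We extract a finite cover, perform the corresponding loops one after the other, and rescale the time interval to $[0,1]$. The intervals $I_i$ are the pauses. We choose $\theta'$ last.
\end{proof}

\subsection{Proof of the inviscid controllability proposition}

We write $u_* = \sum \mu_i^0$ with $\mu_i^0 \in C^\infty_c(B_i)$. Let $\beta_i$ be a smooth function of time, equal to $1$ before $I_i$ and to $0$ after $I_i$. We consider the system
\begin{equation} \label{system}
 \p_t v_i + \PP L_y v_i = 0, \qquad v_i(0) = \PP \mu_i^0, \qquad y = y^0 + \tau \sum_i \beta_i v_i.
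\end{equation}
It has the structure of the Euler equation. Indeed, for $y$ and $v$ divergence free and tangent to $\Gamma$, we have $\PP L_y v = (y\cdot\nabla) v - \nabla q + \PP \sum_k v_k \nabla y_k$, where
\[
 \Delta q = \sum_{j,k} \p_j y_k \, \p_k v_j,
 \qquad
 \p_z q_{\rvert\Gamma} = - ((y\cdot\nabla) n)\cdot v,
 \qquad
 \curl \PP \sum_k v_k \nabla y_k = \sum_k \nabla v_k \times \nabla y_k.
\]
By the Neumann and div-curl estimates, the last two terms of $\PP L_y v$ lose no derivative. Hence, for every integer $s \geq 3$,
\[
 \frac{\mathrm{d}}{\mathrm{d}t} \|v_i\|_{H^s} \leq C_s \big( \|y\|_{H^3} \|v_i\|_{H^s} + \|y\|_{H^s} \|v_i\|_{H^3} \big),
\]
and the usual local theory \cite{Temam} applies. The quadratic terms carry a factor $\tau$. So, for small $\tau$, \eqref{system} has a smooth solution on $[0,1]$, with $v_i$ bounded in $H^3$ and $\p_t v_i$ bounded in $H^2$ independently of $\tau$. Thus $y - y^0 = O(\tau)$ in $C^1([0,1]\times\overline\Omega)$. For small $\tau$, we deduce that $|y| + |\p_t y| \leq \theta$ in $\Omega_{6\delta}$, and that the flow of $y$ maps $\overline{B_i}$ into $\omega$ for $t \in I_i$.

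Let $\mu_i$ solve $\p_t \mu_i + L_y \mu_i = 0$ with $\mu_i(0) = \mu_i^0$. By uniqueness for \eqref{linear}, $\PP\mu_i = v_i$. Therefore $m := m^0 + \tau\sum\beta_i\mu_i$ satisfies $\PP m = y$ and
\[
 \p_t m + L_y m = f := \p_t m^0 + L_y m^0 + \tau \sum_i \dot\beta_i \mu_i \in C^\infty_c((0,1)\times\omega).
\]
So $y$ is an Euler solution with force $f$. It starts from $\tau u_*$ and vanishes near $t = 1$. This proves Proposition \ref{prop.A}. \qed

\section{Analytic estimates near the wall} \label{sec.tools}

From now on, $\delta$ is a fixed admissible number, $t \in [0,1]$ and $\e \in (0,1]$. We write $a \lesssim b$ when $a \leq Cb$ with $C$ depending only on $\Omega$ and $\delta$.

\subsection{Boundary coordinates and analytic norms}

\paragraph{Coordinates.}
Near the wall we use $(x,z) \in \Gamma\times[0,8\delta]$. Vectors keep their Cartesian components. The normal $n$ and the projection $\Pi := \mathrm{Id} - n\otimes n$ do not depend on $z$. Let $T_1,\dots,T_d$ be the tangential projections of the constant basis fields, seen as derivations on $\Gamma$. They span its tangent spaces and commute with $\p_z$. We have
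\[
 \nabla = n\p_z + \nabla', \qquad \nabla' = \sum_j a_j T_j, \qquad \Delta = \p_z^2 + \kappa\p_z + \Delta'.
\]
Here $a_j \cdot n = 0$, $\Delta'$ is a combination of the $T_iT_j$ and of the $T_j$, and all the coefficients are analytic. The volume element is $J \dd x \dd z$, where $\p_z J = \kappa J$ and $J = 1$ on $\Gamma$. If $U\cdot n = 0$, then
\begin{equation} \label{div}
 \diverg (U + Wn) = J^{-1}\p_z(JW) + \nabla'\cdot U
 \quad \text{and} \quad
 \int_\Gamma J \, \nabla'\cdot U \dd x = 0 \ \text{ for each } z.
\end{equation}
If $g$ is the gradient of a harmonic function, then $\Pi\p_z g = \sum a_j (n\cdot T_j g)$ and $n\cdot\p_z g = -\nabla'\cdot g$. Hence
\begin{equation} \label{normal}
 \nabla g \text{ is a combination of the } T_j g \text{ with analytic coefficients.}
\end{equation}

\paragraph{Norms.}
Let $E := H^{3/2}(\Gamma)$. This Hilbert space is an algebra, embedded in $L^\infty(\Gamma)$. We introduce the fast variable $Z := z/\e$, the weight $\Psi := Z^2/(8(1+t))$ and the norm $|F|_\Psi := \|e^\Psi F\|_{L^2(\R_+;E)}$, where the integration is in $Z$. For a word $\alpha = (j_1,\dots,j_k)$, we set $|\alpha| := k$ and $T^\alpha := T_{j_1}\cdots T_{j_k}$. For $p \in \{2,\infty\}$, we define the layer and outer norms
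\begin{align*}
 \cL^p_\rho(F) & := \sum_{k\geq0} \frac{\rho^k}{k!} \max_{|\alpha|=k} \big\| \, | e^{-kt} T^\alpha F |_\Psi \big\|_{L^p(0,1)}, \\
 \cO^p_\rho(G) & := \sum_{k\geq0} \frac{\rho^k}{k!} \max_{|\alpha|=k} \big\| e^{-kt} T^\alpha G \big\|_{L^p((0,1);L^\infty((0,\delta);E))}.
\end{align*}
Functions on $\Gamma$ are regarded as independent of $z$. The radius $\rho$ ranges in $[\rho_0/2,2\rho_0]$, where $\rho_0$ is small and depends only on $\Omega$ and $\delta$. In particular, the geometric coefficients and their first derivatives in $z$, up to order two, have finite $\cO^\infty_{2\rho_0}$ norms. We omit the radius when it is the same on both sides of an inequality.

\paragraph{Calculus rules.}
The Leibniz formula gives, for $F$ supported in $\{z \leq \delta\}$,
\begin{equation} \label{product}
 \cO^p(GG') \lesssim \cO^\infty(G)\cO^p(G'), \quad
 \cL^p(GF) \lesssim \cO^\infty(G)\cL^p(F), \quad
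 \cL^2(GF) \lesssim \cO^2(G)\cL^\infty(F).
\end{equation}
Since $\sigma(k+1)(\rho-\sigma)^k \leq \rho^{k+1}$, each of these norms $\mathcal{N}$ satisfies the Cauchy estimate
\begin{equation} \label{cauchy}
 \mathcal{N}_{\rho-\sigma}(T_j F) \leq e \, \sigma^{-1} \mathcal{N}_\rho(F).
\end{equation}
Let $IF(Z) := \int_Z^\infty F \dd Z'$. For $Z' \geq Z$, we have $\Psi(Z) - \Psi(Z') \leq -(Z'-Z)^2/16$. Thus, by Young's inequality,
\begin{equation} \label{int}
 \cL^p(IF) + \cO^p(IF) \lesssim \cL^p(F), \qquad \cO^p(F) \lesssim \cL^p(\p_Z F),
\end{equation}
the second bound being valid for $F$ vanishing at infinity. Finally, we set
\begin{align*}
 X_\rho(F) & := \cL^\infty_\rho(F) + \cL^\infty_\rho(\p_Z F) + \cL^2_\rho(\p_t F) + \cL^2_\rho(\p_Z^2 F) \\
 & \qquad + \cL^2_\rho((1+Z)F) + \cL^2_\rho((1+Z)\p_Z F) + \sum_j \cL^2_\rho(T_j F), \\
 Y_\rho(G) & := \cO^\infty_\rho(G) + \cO^2_\rho(\p_t G) + \cO^2_\rho(\nabla G).
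\end{align*}
The norm $X_\rho$ also satisfies \eqref{cauchy}. The following operators are bounded for $X_\rho$, uniformly in $\e$: the operator $I$, the multiplication by a smooth compactly supported function of $z$, and, on functions supported in $\{z \leq \delta\}$, the multiplication by a geometric coefficient. This follows from \eqref{product} and \eqref{int}, because $\p_Z I = -\mathrm{Id}$, $\p_Z = \e\p_z$ and $Z\p_Z = z\p_z$.

\subsection{Estimate for harmonic fields}

The next estimate loses neither a derivative nor any part of the radius.

\begin{lemma} \label{lem.neumann}
 Let $\rho_0$ be small enough. If $h(t)$ is harmonic in $\Omega_{2\delta}$ and $\p_z h = b$ on $\Gamma$, then
 \[
  \cO^p_\rho(\nabla h) \lesssim \cO^p_\rho(b) + \|\nabla h\|_{L^p((0,1);L^2(\Omega_{2\delta}))}.
 \]
\end{lemma}

\begin{proof}
 We use the commutator method of Nelson \cite{Nel}. For a differential operator $L$, we have $T^\alpha L = \sum_{\beta} L_\beta T^{\alpha\setminus\beta}$. The sum runs over the $2^{|\alpha|}$ subwords $\beta$ of $\alpha$, and $L_\beta$ is the iterated commutator of $L$ with the letters of $\beta$. Each commutator preserves the order and differentiates the coefficients at most once. So Cauchy's inequalities, on $|\beta|$ nested complex neighbourhoods, show that for $L = \Delta$ and $L = T_j$ the coefficients of $L_\beta$ are $\lesssim \Lambda^{|\beta|}|\beta|!$ in $C^2$, for some $\Lambda = \Lambda(\Omega,\delta)$.

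 We normalize $h$ to have zero mean on each component of $\Omega_{2\delta}$. Let $H := \zeta(z) h$, where the cut-off $\zeta$ equals $1$ on $[0,\delta]$ and $0$ beyond $3\delta/2$. The function $\Delta H$ is supported in $\{\delta \leq z \leq 3\delta/2\}$. By the interior analytic estimates for $h$, $\|T^\alpha \Delta H\|_{H^1} \lesssim \Lambda^{|\alpha|} |\alpha|! \, \|\nabla h\|_{L^2(\Omega_{2\delta})}$, up to increasing $\Lambda$. Moreover, $T^\alpha H$ vanishes near $z = 2\delta$ and $\p_z T^\alpha H = T^\alpha b$ on $\Gamma$. Hence
 \[
  \|T^\alpha H\|_{H^3(\Omega_{2\delta})} \lesssim \|\Delta T^\alpha H\|_{H^1(\Omega_{2\delta})} + \|T^\alpha b\|_E.
 \]
 Let $h_k$ and $b_k$ be the maxima over $|\alpha| = k$ of $\|e^{-kt}T^\alpha H\|_{L^p(H^3)}$ and $\|e^{-kt}T^\alpha b\|_{L^p(E)}$. We obtain
 \[
  h_k \lesssim b_k + \Lambda^k k! \, \|\nabla h\|_{L^p(L^2)} + \sum_{l=1}^k \binom{k}{l} \Lambda^l \, l! \, h_{k-l}.
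 \]
 We multiply by $\rho^k/k!$ and sum over a finite range $0 \leq k \leq k_0$. If $\Lambda\rho_0$ is small, the last term is absorbed. This bounds $\sum \rho^k h_k/k!$ by the right-hand side of the lemma. To conclude, we commute $T^\alpha$ with $\p_z$ and $T_j$, and we use \eqref{product} and the trace embedding $H^2(\Omega_{2\delta}) \subset L^\infty((0,\delta);E)$.
\end{proof}

\subsection{Estimate for the heat equation}

The next estimate gains a full tangential derivative, thanks to the factors $e^{-kt}$.

\begin{lemma} \label{lem.heat}
 Assume that $G$ vanishes on $\Gamma$ at $t = 0$. The solution to
 \[
  (\p_t - \p_Z^2) V = F \ \text{ for } Z > 0, \qquad V_{\rvert Z=0} = G_{\rvert\Gamma}, \qquad V(0) = 0
 \]
 satisfies $X_\rho(V) \lesssim \cL^2_\rho(F) + Y_\rho(G)$.
\end{lemma}

\begin{proof}
 We subtract from $V$ the product of $G_{\rvert\Gamma}$ by a fixed cut-off function of $Z$. This reduces the proof to the case $G = 0$. For $|\alpha| = k$, the functions $V_\alpha := e^{-kt}T^\alpha V$ and $F_\alpha := e^{-kt}T^\alpha F$ satisfy $(\p_t + k - \p_Z^2)V_\alpha = F_\alpha$. The following computations are justified by solving on $(0,Z_*)$ with null Dirichlet conditions and letting $Z_* \to \infty$.

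 Let $M := k + 1 + Z^2$. We take the scalar product in $L^2(\R_+;E)$ with $Me^{2\Psi}V_\alpha$. We use the identity $-\p_t\Psi = 2(\p_Z\Psi)^2$ and the inequalities
 \[
  2 \p_Z\Psi \, ab \leq \tfrac23 a^2 + \tfrac32 (\p_Z\Psi)^2 b^2,
  \qquad
  2Z \, ab \leq \tfrac16 M a^2 + 6 b^2.
 \]
 Since $k + 1 + \frac12(\p_Z\Psi)^2 \geq M/128$, we get
 \[
  \frac12\frac{\mathrm{d}}{\mathrm{d}t} |\sqrt M V_\alpha|_\Psi^2 + \frac16 |\sqrt M \p_Z V_\alpha|_\Psi^2 + \frac1{128} |M V_\alpha|_\Psi^2
  \leq 7 |\sqrt M V_\alpha|_\Psi^2 + |F_\alpha|_\Psi |M V_\alpha|_\Psi.
 \]
 Next, the scalar product with $e^{2\Psi}\p_t V_\alpha$ gives, as $\p_t\Psi \leq 0$,
 \[
  \frac{\mathrm{d}}{\mathrm{d}t} |\p_Z V_\alpha|_\Psi^2 + |\p_t V_\alpha|_\Psi^2 \leq | F_\alpha - kV_\alpha - 2\p_Z\Psi\,\p_Z V_\alpha |_\Psi^2.
 \]
 By Gr\"onwall's lemma and the equation,
 \[
  \sup_t \big( |V_\alpha|_\Psi^2 + |\p_Z V_\alpha|_\Psi^2 \big)
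  + \int_0^1 \big( |MV_\alpha|_\Psi^2 + |\sqrt M \p_Z V_\alpha|_\Psi^2 + |\p_t V_\alpha|_\Psi^2 + |\p_Z^2 V_\alpha|_\Psi^2 \big)
  \lesssim \int_0^1 |F_\alpha|_\Psi^2.
 \]
 We take square roots and sum with the weights $\rho^k/k!$. For the time derivative, we note that $e^{-kt}T^\alpha\p_t V = \p_t V_\alpha + kV_\alpha$. For the tangential derivatives, we use $M \geq k$ and
 \[
  \cL^2_\rho(T_j V) \leq \frac{e}{\rho} \sum_{k\geq1} \frac{\rho^k}{k!} \max_{|\alpha|=k} \big\| \, |kV_\alpha|_\Psi \big\|_{L^2(0,1)}. \qedhere
 \]
\end{proof}

\section{Construction of the approximate solution} \label{sec.app}

We prove Proposition \ref{prop.B}. Let $y$ satisfy \eqref{quiet} for some $\theta \leq \delta/2$, to be chosen later. The constants in $\lesssim$ do not depend on $\theta$ or $y$. We denote by $C_y$ constants which may also depend on $y$ and $f$, but not on $\e$.

The approximate solution is the sum of an outer flow and of a boundary layer. The outer flow imposes a tangential velocity on the layer, and the layer sends back a normal flux $b$ of order $\e$. We first construct the outer flow for a given flux.

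\subsection{The outer flow}

\paragraph{Definition.}
Let $\chi \in C^\infty_c(\Omega)$ vanish in $\Omega_{2\delta}$ and equal $1$ in $\Omega\setminus\Omega_{3\delta}$. Functions compactly supported in $\Omega$ are extended by zero to $\T$. On $\T$, let $\PP_\T$ be the projection on divergence free fields, let $\langle v\rangle$ be the mean of $v$, and let $\cB := \curl(-\Delta)^{-1}$. A divergence free field satisfies $v = \langle v\rangle + \cB\curl v$. We set
\[
 K_0 v := \langle v\rangle + \cB(\chi\curl v), \qquad Kv := \PP\big( (K_0v)_{\rvert\Omega} \big).
\]
Thus $Kv = K_0v - \nabla q$, where $q$ is harmonic in $\Omega$ and $\p_z q = K_0v\cdot n$ on $\Gamma$. The operator $K$ is bounded from $H^s(\T)$ to $H^s(\Omega)$ for $s \geq 0$. The field $K_0v$ is harmonic within a distance $2\delta$ of $\Gamma$, on both sides. So the interior analytic estimates, Lemma \ref{lem.neumann} at radius $2\rho_0$, \eqref{normal} and \eqref{cauchy} give
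\begin{equation} \label{smoothing}
 \cO^\infty_{\rho_0}(Kv) + \cO^\infty_{\rho_0}(\nabla Kv) \lesssim \|v\|_{L^\infty((0,1);H^{-1}(\T))}.
\end{equation}

Let $b \in H^1((0,1);H^4(\Gamma))$ satisfy $\int_\Gamma b = 0$, and let $|b|$ be its norm in $L^\infty((0,1);H^4(\Gamma))$. We set $g := \nabla h$, where $h$ is harmonic in $\Omega$ and $\p_z h = b$ on $\Gamma$. Then $\|g\|_{L^\infty(H^4)} \lesssim |b|$. We solve, on $\T$,
\begin{equation} \label{outer}
 \p_t v + \PP_\T(\curl v\times a) - \e^2\Delta v = \PP_\T f, \qquad a := \chi(Kv + g), \qquad v(0) = y(0).
\end{equation}
We define $u^\sharp := Kv$ and the outer flow $\uo := u^\sharp + g$. This field is divergence free and $\uo\cdot n = b$ on $\Gamma$. We also set $Y^\sharp(G) := \cO^\infty_{\rho_0}(G) + \cO^\infty_{\rho_0}(\p_t G) + \cO^\infty_{\rho_0}(\nabla G)$.

\begin{lemma} \label{lem.outer}
 For small $\e$ and $|b| \leq \sqrt\e$, equation \eqref{outer} has a unique solution on $[0,1]$, and
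 \begin{gather}
  \|\uo - y\|_{L^\infty(H^4)} \leq C_y(\e^2 + |b|), \qquad Y^\sharp(u^\sharp) \lesssim \theta + C_y(\e^2 + |b|), \label{O1} \\
  \big\| \PP\big( \p_t\uo + (\uo\cdot\nabla)\uo - \e^2\Delta\uo - f \big) \big\|_{L^\infty(L^2)} \leq C_y e^{-\delta/\e}. \label{O2}
 \end{gather}
 If $\tilde u^\sharp$ is associated with another such flux $\tilde b$, then
 \begin{equation} \label{O3}
  Y^\sharp(u^\sharp - \tilde u^\sharp) \leq C_y |b - \tilde b|.
 \end{equation}
\end{lemma}

\begin{proof}
 \emph{Step 1: the reference solution.} Let $m$ solve $\p_t m + L_y m = f$ with $m(0) = y(0)$. By uniqueness for \eqref{linear}, $\PP m = y$. By \eqref{quiet}, $m$ vanishes in $\Omega_{5\delta}$. Let $v^0 := \PP_\T m$. Then $\chi \curl v^0 = \curl v^0$, so $Kv^0 = y$. By \eqref{lie}, $v^0$ solves \eqref{outer} with $\e = 0$ and $b = 0$. In $\Omega_{5\delta}$, $y$ is a harmonic gradient which is tangent to $\Gamma$. So Lemma \ref{lem.neumann}, \eqref{normal} and \eqref{cauchy} give $Y^\sharp(y) \lesssim \theta$.

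 \emph{Step 2: existence and stability.} Equation \eqref{outer} is semilinear parabolic, hence locally well-posed in $H^4$. With $\xi := \curl v$, it reads
 \begin{equation} \label{vort}
  \p_t\xi + (a\cdot\nabla)\xi - (\xi\cdot\nabla)a + \xi\diverg a - \e^2\Delta\xi = \curl f,
  \qquad
  \frac{\mathrm{d}}{\mathrm{d}t}\langle v\rangle = \langle f - \xi\times a\rangle.
 \end{equation}
 Let $N(t) := |\langle v - v^0\rangle| + \|\curl(v - v^0)\|_{H^3}$, which is equivalent to $\|v - v^0\|_{H^4}$. We have $\|a - \chi y\|_{H^4} \lesssim N + |b|$. The $H^3$ energy estimate for the difference of the two vorticity equations gives $\dot N \leq C_y(N + N^2 + |b| + \e^2)$. So, for small $\e$, the solution exists on $[0,1]$ and $N \leq C_y(\e^2 + |b|)$. By \eqref{outer}, the same bound holds for $\p_t(v - v^0)$ in $H^{-1}$. With \eqref{smoothing}, this proves \eqref{O1}.

 For two fluxes, both vorticities are bounded in $H^3 \subset W^{1,\infty}$. The $L^2$ estimate for the difference of the equations \eqref{vort} then gives
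 \[
  \|v - \tilde v\|_{L^\infty(H^1)} + \|\p_t(v - \tilde v)\|_{L^\infty(H^{-1})} \leq C_y |b - \tilde b|,
 \]
 and \eqref{O3} follows from \eqref{smoothing}.

 \emph{Step 3: confinement of the vorticity.} We extend $z$ by $0$ outside $\Omega$ and we set $\phi := \max(5\delta - \delta t - z, 0)$. This Lipschitz function vanishes on the supports of $f$ and of $\xi(0)$. Where $\phi > 0$, we have $|a| \leq \theta + C_y\sqrt\e \leq \delta$. Hence $\p_t\phi + a\cdot\nabla\phi \leq 0$ almost everywhere. We multiply \eqref{vort} by $e^{2\phi/\e}\xi$ and we use $2\e|\nabla\xi||\xi| \leq \e^2|\nabla\xi|^2 + |\xi|^2$. This gives $\|e^{\phi/\e}\xi\|_{L^2(\T)} \leq C_y$. Therefore
 \begin{equation} \label{confine}
  \|\xi\|_{L^2(\{z \leq 3\delta\})} \leq C_y e^{-\delta/\e}.
 \end{equation}

 \emph{Step 4: the error.} Let $v' := \cB((1-\chi)\xi)$. In $\Omega$, the field $\uo - v + v'$ is a harmonic gradient. So the field in \eqref{O2} equals
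 \[
  \PP\big( - (\p_t - \e^2\Delta)v' - \curl v'\times\uo + (1-\chi)\xi\times\uo \big).
 \]
 The last two terms are $O(e^{-\delta/\e})$ in $L^2$, by \eqref{confine} and \eqref{O1}. Since $(1-\chi)\curl f = 0$, we also have
 \[
  (\p_t - \e^2\Delta)v' = \cB\big( - (1-\chi)\curl(\xi\times a) + \e^2[\Delta,\chi]\xi \big).
 \]
 The argument of $\cB$ is $O(e^{-\delta/\e})$ in $H^{-1}(\T)$, by \eqref{confine}. This proves \eqref{O2}.
\end{proof}

\subsection{The boundary layer}

Let $\mathcal{X}_\rho$ be the space of fields $U(t,x,Z)$ with $U\cdot n = 0$, $U(0) = 0$ and $X_\rho(U) < \infty$, which vanish for $z \geq \delta$. We associate the following profiles with $U$.

\paragraph{Normal velocity and flux.}
We set
\[
 W := \e J^{-1} I(J\,\nabla'\cdot U), \qquad w := U + Wn, \qquad b := -W_{\rvert Z=0}.
\]
By \eqref{div}, $\diverg w = 0$ and $\int_\Gamma b = 0$. Let $\uo = u^\sharp + g$ be the outer flow associated with $b$. Then $(\uo + w)\cdot n = 0$ on $\Gamma$, and $\uo(0) = y(0)$ since $b(0) = 0$.

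\paragraph{Pressure and source term.}
We set
\begin{align*}
 R & := - \e\kappa\,\p_Z w - \e^2\Delta' w + ((\uo + w)\cdot\nabla) w + (w\cdot\nabla)\uo, \\
 \pi & := \e I\big( (\p_t - \p_Z^2)W + n\cdot R \big), \\
 F & := -\Pi R - \nabla'\pi.
\end{align*}
These functions vanish for $z \geq \delta$. The pressure $\pi$ solves the normal momentum equation exactly, so that
\begin{equation} \label{layer}
 \p_t w - \e^2\Delta w + ((\uo + w)\cdot\nabla) w + (w\cdot\nabla)\uo + \nabla\pi = (\p_t - \p_Z^2)U - F.
\end{equation}

\paragraph{Next profile.}
Let $V$ be the solution to
\[
 (\p_t - \p_Z^2)V = F, \qquad V_{\rvert Z=0} = -\Pi\uo_{\rvert\Gamma}, \qquad V(0) = 0.
\]
Its data are tangential, so $V\cdot n = 0$. We set $\cF(U) := \chi_0(z)V$, where the cut-off $\chi_0$ equals $1$ on $[0,\delta/2]$ and $0$ beyond $\delta$.

\medskip

The map $\cF$ loses tangential derivatives. The one lost by convection is recovered by Lemma \ref{lem.heat}. Each of the others comes with a factor $\e$, and costs only $O(\e)$ on the radius.

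\begin{lemma} \label{lem.contraction}
 There exists $C_0 \geq 1$, depending only on $\Omega$ and $\delta$, such that the following holds for small $\e$. Let $\lambda, r \in (0,1]$, $\sigma := \e/\lambda$ and $\rho_0/2 + 3\sigma \leq \rho \leq \rho_0$. If $U$ and $\tilde U$ belong to the ball of radius $r$ of $\mathcal{X}_\rho$, then
 \begin{align}
  X_{\rho-3\sigma}(\cF(U)) & \leq C_0\theta + C_0(\lambda + \theta + r) r, \label{C1} \\
  X_{\rho-3\sigma}(\cF(U) - \cF(\tilde U)) & \leq C_0(\lambda + \theta + r) X_\rho(U - \tilde U). \label{C2}
 \end{align}
 The bound \eqref{C1} also holds for $\cL^2_{\rho-3\sigma}(F)$ and $X_{\rho-3\sigma}(V)$.
\end{lemma}

\begin{proof}
 \emph{Step 1: the fields $W$, $g$ and $u^\sharp$.} The norm $X_\rho(U)$ contains $\cL^2_\rho(T_jU)$. So \eqref{int} and Lemma \ref{lem.neumann} give, without loss of radius,
 \begin{equation} \label{S1}
  \cO^2_\rho(W/\e) + \cO^2_\rho(g/\e) \lesssim X_\rho(U).
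 \end{equation}
 By \eqref{cauchy}, the operators $\e T_j$ have norm $\lesssim \lambda$ from the radius $\rho$ to the radius $\rho - \sigma$. Applied to the definition of $W$, this bounds $X_{\rho-\sigma}(W)$, $\cO^\infty_{\rho-\sigma}(b)$ and $\cO^2_{\rho-\sigma}(\p_t b)$ by a multiple of $\lambda X_\rho(U)$. Applied to $g/\e$, with \eqref{S1} and \eqref{normal}, it gives the same bound for $\cO^2_{\rho-\sigma}(\nabla g)$. Using Lemma \ref{lem.neumann} for $g$ and $\p_t g$, we obtain
 \begin{equation} \label{S2}
  X_{\rho-\sigma}(W) + Y_{\rho-\sigma}(g) \lesssim \lambda X_\rho(U).
 \end{equation}
 In particular, $X_{\rho-\sigma}(w) \lesssim X_\rho(U)$.

 Since $\rho \geq \rho_0/2$, the analytic norms control any fixed tangential Sobolev norm. Thus $|b| \lesssim \e X_\rho(U)$, and Lemma \ref{lem.outer} applies. For $\e$ small in terms of $y$ and $\theta$, it gives
 \begin{equation} \label{S3}
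  Y^\sharp(u^\sharp) \lesssim \theta, \qquad Y^\sharp(u^\sharp - \tilde u^\sharp) \leq \theta X_\rho(U - \tilde U).
 \end{equation}
 This is the only point of the lemma where the size of $y$ matters, and it is compensated by the factor $\e$ in the flux.

 \emph{Step 2: the term $R$.} We work at the radius $\rho - 2\sigma$ and we assume that $\e \leq \theta$. The two viscous terms of $R$ are $\lesssim \e r$ in $\cL^2$. Indeed, in $\e^2\Delta' w$, one derivative is contained in $X(w)$ and the other one is handled by \eqref{cauchy}. For the convection terms, we write
 \[
  ((\uo + w)\cdot\nabla) w = ((\uo + w)\cdot\nabla') w + \frac{u^\sharp\cdot n}{z} \, Z\p_Z w + \frac{g\cdot n + W}{\e} \, \p_Z w.
 \]
 Since $u^\sharp\cdot n = 0$ on $\Gamma$, we have $\cO^\infty(u^\sharp\cdot n/z) \lesssim \cO^\infty(\nabla u^\sharp)$. By \eqref{product}, the $\cL^2$ norm of the convection terms of $R$ is bounded by a multiple of
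 \begin{multline*}
  \cO^\infty(\uo + w) \sum_j \cL^2(T_j w) + \cO^\infty(\nabla u^\sharp) \, \cL^2(Z\p_Z w) \\
  + \big( \cO^2(g/\e) + \cO^2(W/\e) \big) \cL^\infty(\p_Z w) + \cO^2(\nabla\uo) \, \cL^\infty(w).
 \end{multline*}
 In each product, the second factor is $\lesssim X(w) \lesssim r$. The first one is $\lesssim \theta + r$, by \eqref{int} and \eqref{S1}--\eqref{S3}. Hence $\cL^2_{\rho-2\sigma}(R) \lesssim (\theta + r) r$.

 \emph{Step 3: conclusion.} By \eqref{cauchy} and \eqref{int},
 \[
  \cL^2_{\rho-3\sigma}(\nabla'\pi) \lesssim \lambda \big( X_{\rho-2\sigma}(W) + \cL^2_{\rho-2\sigma}(R) \big).
 \]
 So $\cL^2_{\rho-3\sigma}(F) \lesssim (\lambda + \theta + r) r$. Moreover $Y_{\rho-\sigma}(\Pi\uo) \lesssim \theta + \lambda r$, and $\uo$ vanishes on $\Gamma$ at $t = 0$. Lemma \ref{lem.heat} now gives \eqref{C1}.

 The fields $W$, $w$ and $g$ depend linearly on $U$, so \eqref{S1} and \eqref{S2} hold for differences. Each term of $R$ is linear or bilinear in $(w,g,u^\sharp)$. Using the second bound of \eqref{S3}, the same estimates give \eqref{C2}.
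\end{proof}

\subsection{Proof of the approximation proposition}

\paragraph{Iteration.}
We fix $\lambda := 1/(4C_0)$ and $r := 2C_0\theta$. We require that $C_0(\theta + r) \leq 1/4$. Then the right-hand side of \eqref{C1} is at most $r$, and the factor in \eqref{C2} is at most $1/2$. Let $U_0 := 0$, $U_{j+1} := \cF(U_j)$ and $\rho_j := \rho_0 - 3j\sigma$. By induction, as long as $\rho_{j+1} \geq \rho_0/2$,
\begin{equation} \label{iterate}
 X_{\rho_{j+1}}(U_{j+1}) \leq r, \qquad X_{\rho_{j+1}}(U_{j+1} - U_j) \leq 2^{-j} r.
\end{equation}
We stop at $j_* := \lfloor \rho_0/(6\sigma) \rfloor - 1$. We set
\[
 c := \frac13 \min\Big( \delta, \frac{\lambda\rho_0\ln 2}{6} \Big), \qquad \text{so that} \qquad 2^{-j_*} \leq 4 e^{-3c/\e}.
\]
The constant $c$ does not depend on $\theta$. From now on, $U := U_{j_*}$, and $w$, $\uo$, $F$, $V$ are the associated profiles.

\paragraph{Error in the equation.}
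The right-hand side of \eqref{layer} is
\[
 (\p_t - \p_Z^2)U - F = (\p_t - \p_Z^2)(U_{j_*} - U_{j_*+1}) + (\chi_0 - 1)F - [\p_Z^2,\chi_0]V.
\]
The first term is controlled by \eqref{iterate}. The other two are supported in $\{Z \geq \delta/(2\e)\}$, where $e^{-\Psi} \leq e^{-\delta^2/(64\e^2)}$. Together with \eqref{O2}, this shows that $\uo + w$ solves the Navier-Stokes equation up to a gradient and an error of size $C_y e^{-3c/\e}$ in $L^2((0,1)\times\Omega)$.

\paragraph{Error in the boundary condition.}
The trace $\gamma := (\uo + w)_{\rvert\Gamma}$ is tangential and vanishes at $t = 0$. By the definition of $\cF$, it is the difference of the tangential traces of the outer flows associated with $U_{j_*}$ and $U_{j_*-1}$. By \eqref{S2}, \eqref{S3} and \eqref{iterate}, it is $\lesssim e^{-3c/\e}$ in $H^1((0,1);H^{5/2}(\Gamma))$. Let $w'(t)$ be the solution to the steady Stokes problem in $\Omega$ with boundary value $\gamma(t)$. It is $\lesssim e^{-3c/\e}$ in $H^1((0,1);H^3(\Omega))$. We define
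\[
 \uapp := \uo + w - w'.
\]
This field is bounded and divergence free, and it belongs to $H^1(L^2)\cap L^2(H^2)$. It vanishes on $\Gamma$ and starts from $y(0)$.

\paragraph{Size of the approximate solution.}
We have $X_{\rho_0/2}(w) \lesssim \theta$. By \eqref{int}, \eqref{cauchy} and the change of variables $z = \e Z$,
\[
 \|w\|_{L^\infty(L^2)} + \e\|\nabla w\|_{L^2(L^2)} \lesssim \e^{1/2},
 \qquad
 \|\nabla w\|_{L^1(L^\infty)} \leq C_1\theta/\e,
\]
where $C_1$ depends only on $\Omega$ and $\delta$. By \eqref{O1}, $\uo - y$ is $O(\e)$ in $L^\infty(H^4)$. This proves \eqref{B2}. We finally fix $\theta$ so small that, in addition to the previous requirements, $C_1\theta \leq c$. This gives the second estimate of \eqref{B1}. The terms involving $w'$ add at most $C_y\e^{-1}e^{-3c/\e}$ to the error in $L^1(L^2)$, which gives the first one. The proof of Proposition \ref{prop.B} is complete. \qed

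\end{document}
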